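\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{booktabs,tabularx}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\height}{ht}
\DeclareMathOperator{\Supp}{Supp}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}

\title[Total ranks over singular rings and in mixed characteristic]
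{The Generalized Total Rank Conjecture over Singular Rings and in Mixed Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the generalized total rank conjecture over every Noetherian ring of characteristic $2$,
both for complexes and for differential modules with a finite projective flag. We then show that it
fails in mixed characteristic $(0,2)$, even over regular rings, where the optimal bound for
differential modules is $(1+o(1))2^{d-1}$ in dimension $d$. It follows that a Noetherian local ring
$R$ of dimension $d\ge15$ satisfies the conjecture if and only if $\dim R/2R=d$. We also give an
exponential lower bound in each positive residue characteristic, and prove Avramov's total rank
conjecture for modules over all complete intersections. The main tool is a Tate diagonal over the
perfection of $R$, measured by normalized length.
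\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Over a Noetherian local ring $R$ of dimension $d$, the Koszul complex on a system of parameters has
rank $2^d$ and nonzero homology of finite length. Several conjectures assert that no smaller rank
is possible. Avramov's \emph{total rank conjecture}~\cite{AB} asserts this for free resolutions of
modules. The \emph{generalized total rank conjecture} asserts it for all bounded complexes of finite
free modules, and Avramov, Buchweitz, and Iyengar~\cite[Conjecture~5.3]{ABI} extended it to
differential modules with a finite free flag.

Iyengar and Walker~\cite{IW} disproved the generalized conjecture when $d\ge8$ and the residue
characteristic is not $2$. For rings of characteristic $2$, VandeBogert and
Walker~\cite[Theorem~1.7]{VW} proved it for complexes concentrated in degrees $0,\dots,d+1$.
Recently VandeBogert~\cite{V} proved it for all flagged differential modules over \emph{regular}
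rings of characteristic $2$, and deduced Carlsson's conjecture for elementary abelian $2$-groups.
These results leave two cases undecided: singular rings of characteristic $2$, and rings of mixed
characteristic $(0,2)$. We treat both. In the first case the conjecture is true.

\begin{thmintro}\label{thm:two}
Let $R$ be any Noetherian ring of characteristic $2$ with connected spectrum. Every differential
$R$-module $P$ with a finite projective flag and $H(P)\ne0$ satisfies
$\rank_R(P)\ge2^{\codim_RH(P)}$.
\end{thmintro}

This is a consequence of a local bound valid at every prime $p$. Once $p$ is fixed, call $P$
\emph{admissible} if it is a bounded complex of finite free modules, or if $p=2$ and it is a
differential module with a finite free flag.

\begin{thmintro}\label{thm:local}
Let $R$ be a Noetherian local ring of residue characteristic $p>0$. If $P$ is admissible over $R$
and $H(P)$ is nonzero of finite length, then
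\[
 \rank_R(P)^{p-1}\ \ge\ p^{\dim R/pR}.
\]
\end{thmintro}

Iyengar and Walker~\cite[Remark~4.9]{IW} asked whether the rank must grow exponentially with the
dimension. Theorem~\ref{thm:local} shows that it does in each fixed positive residue
characteristic. An inequality of the same shape for free simplicial actions of $(\Z/p)^r$ is
announced in~\cite{V} as work of VandeBogert and Walker.

If $2$ is part of a system of parameters, Theorem~\ref{thm:local} gives only $2^{d-1}$. One would
like to recover the missing factor of $2$, but this is impossible. Let $\rho(R)$ be the least rank
of a differential $R$-module with a finite free flag and nonzero finite-length homology. Let
$\rho_c(R)$ be the corresponding minimum for complexes, so that $\rho(R)\le\rho_c(R)\le2^d$.

\begin{thmintro}\label{thm:mixed}
Let $R$ be a Noetherian local ring of residue characteristic $2$ and dimension $d$ with
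$\dim R/2R=d-1$, for example $\Z_2[[x_1,\dots,x_{d-1}]]$.
\begin{enumerate}
\item With $c=(2+\sqrt2)/4<1$, one has
\[
 2^{d-1}\ \le\ \rho(R)\ \le\ 2^{d-1}\bigl(1+3c^{\lfloor(d-1)/2\rfloor}\bigr).
\]
Moreover, $\rho(R)\le2^d-2^{d-6}$ if $d\ge9$.
\item If $d\ge15$, then $\rho_c(R)<2^d$. As $d\to\infty$, one has
$\rho_c(R)\le(\frac34+o(1))2^d$, uniformly in $R$.
\end{enumerate}
\end{thmintro}

So for $p=2$ the bound of Theorem~\ref{thm:local} is asymptotically optimal over every ring, and it
is attained when $\dim R/2R=d$. Outside small dimensions, we can now say exactly which rings satisfy
the conjecture.

\begin{corintro}\label{cor:iff}
For a Noetherian local ring $R$ of dimension $d\ge15$, the following are equivalent:
\[
 \textup{(i)}\ \ \rho_c(R)=2^d;\qquad \textup{(ii)}\ \ \rho(R)=2^d;\qquad
 \textup{(iii)}\ \ \dim R/2R=d.
\]
Conditions \textup{(ii)} and \textup{(iii)} are already equivalent for $d\ge9$.
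\end{corintro}

Resolutions behave better. Walker~\cite{W} proved the total rank conjecture for modules without
$2$-torsion over locally complete intersection rings, and it holds over all rings containing a
field~\cite{W,VW}. In mixed characteristic $(0,2)$ the bound obtained in~\cite{VW} is $2^{d-1}$,
even for regular rings. Here the factor of $2$ can be recovered.

\begin{thmintro}\label{thm:modules}
Let $R$ be a Noetherian ring with connected spectrum that is locally a complete intersection. If
$P$ is a finite resolution of a nonzero module $M$ by finitely generated projective modules, then
$\sum_i\rank_RP_i\ge2^{\codim_RM}$.
\end{thmintro}

Table~\ref{tab:status} compares these statements with earlier work. We do not determine the best
asymptotic constant for complexes in Theorem~\ref{thm:mixed}(2), which lies between $\frac12$ and
$\frac34$. Nor do we claim that the thresholds $9$ and $15$, or the bound for odd $p$, are optimal.

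\begin{table}[t]
\caption{Rank bounds over a local ring of dimension $d$.}
\label{tab:status}
\centering
\footnotesize
\renewcommand{\arraystretch}{1.15}
\begin{tabularx}{\textwidth}{@{}>{\raggedright\arraybackslash}p{.27\textwidth}
 >{\raggedright\arraybackslash}X>{\raggedright\arraybackslash}X@{}}
\toprule
Setting & Earlier results & This paper\\
\midrule
Characteristic $2$
& $2^d$ for regular rings~\cite{V} and for complexes of length at most $d+1$~\cite{VW}.
& $2^d$ for all rings and all finite flags.\\
\addlinespace[2pt]
Mixed characteristic $(0,2)$, with $2$ a parameter
& $2^{d-1}$ for complexes of length $d$~\cite{VW} and, from~\cite{V}, when $R/2R$ is regular.
& $2^{d-1}$ always, asymptotically sharp for flags; $2^d$ fails for complexes.\\
\addlinespace[2pt]
Characteristic $p>2$
& $2^d$ fails for $d\ge8$~\cite{IW}.
& $p^{d/(p-1)}$ for complexes over all rings.\\
\addlinespace[2pt]
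Resolutions over complete intersections
& $2^d$ when $2$ is a unit~\cite{W} or zero~\cite{VW}.
& $2^d$ in every characteristic.\\
\bottomrule
\end{tabularx}
\end{table}

The strategy for Theorem~\ref{thm:local} is VandeBogert's~\cite{V}. One finds a Frobenius twist of
$H(P)$ in the Tate construction of a tensor power of $P$, bounds the homology of that power using
the flag, and cancels a length as in~\cite{W}. His identification of the Tate homology uses a finite
free resolution of $H(P)$, and it can fail over a singular ring~\cite[Example~3.8]{V}. We replace it
by a statement about perfect rings that needs no resolution.

Let $(X,\partial)$ be a differential module with an action of the cyclic group
$C_p=\langle\tau\rangle$, and put $\nu=1+\tau+\dots+\tau^{p-1}$. For an indeterminate $u$, define a
differential module
\begin{equation}\label{eq:T}
 T(X)=X[u]\oplus X[u],\qquad D(x,y)=\bigl(\partial x+u\nu y,\ (\tau-1)x-\partial y\bigr).
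\end{equation}
Inverting $u$ gives a form of the Tate construction.

\begin{thmintro}\label{thm:diagonal}
Let $B$ be a perfect ring of characteristic $p$, let $P$ be admissible over $B$, and let $C_p$
permute the factors of $P^{\otimes p}=P\otimes_B\dots\otimes_BP$. There is an injective
$\Ff_p[u]$-linear map
\[
 \Delta\colon H(P)[u]^{\oplus2}\longrightarrow H\bigl(T(P^{\otimes p})\bigr)
\]
such that $\Delta(bz)=b^p\Delta(z)$ for $b\in B$ and a power of $u$ annihilates the cokernel.
\end{thmintro}

We apply this to the perfection $B$ of a complete local domain $R$ of dimension $d$. Ordinary
lengths over $B$ are usually infinite, so we measure homology by Faltings's normalized
length~\cite{Fa}; see~\cite{CLMST} for its relation to Hilbert--Kunz theory. It plays the role that
limits over Frobenius powers play in~\cite{W,VW}. Writing $h$ for the normalized length of homology
and $P_B=P\otimes_RB$, we obtain
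\[
 p^d\,h(P_B)\ \le\ h(P_B^{\otimes p})\ \le\ \rank_R(P)^{p-1}h(P_B),\qquad 0<h(P_B)<\infty.
\]
Section~\ref{sec:bound} proves these inequalities, and Section~\ref{sec:diagonal} proves
Theorem~\ref{thm:diagonal}. The map $\Delta$ comes from Steenrod's power map
$z\mapsto z^{\otimes p}$, which also underlies work of Kaledin~\cite{Ka} and the Tate diagonal of
Nikolaus and Scholze~\cite{NS}. The point here is that, when $B$ is perfect, tensor powers over $B$
and over $\Ff_p$ have the same Tate homology.

The examples of Section~\ref{sec:examples} start from the symplectic form $\omega$ in an exterior
algebra, as do those of Iyengar and Walker. Their construction saves nothing in residue
characteristic $2$, because there $\omega^2=0$. Integrally, however, $\omega^2=2\gamma$, where
$\gamma$ is the divided square of $\omega$. This relation lets us make the homology $2$-power
torsion without doubling the rank. Section~\ref{sec:modules} proves Theorem~\ref{thm:modules} by
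replacing the eigenspace decomposition in Walker's argument with a truncated Euler characteristic
of $C_2$-homology.

\section{Normalized length and the rank bound}\label{sec:bound}

All rings are commutative. A \emph{differential module} is a module $P$ with a square-zero
endomorphism $\partial$, and $H(P)=\ker\partial/\im\partial$. Following~\cite{ABI}, a \emph{finite
projective flag} is a filtration $0=P^0\subseteq\dots\subseteq P^l=P$ with finitely generated
projective subquotients and $\partial P^i\subseteq P^{i-1}$. It is a \emph{finite free flag} if the
subquotients are free. In that case $P$ has a \emph{triangular basis} $b_1,\dots,b_r$, meaning that
each $\partial b_i$ lies in the span of $b_1,\dots,b_{i-1}$. A bounded complex of finite free modules
has a homogeneous triangular basis. The codimension of a module is the least height of a prime in
its support.

\begin{lemma}\label{lem:support}
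Let $P$ be a differential module with a finite projective flag over a Noetherian ring $R$. A prime
$\fq$ lies in $\Supp H(P)$ if and only if $H(P\otimes_R\kappa(\fq))\ne0$.
\end{lemma}

\begin{proof}
We may assume that $R$ is local with maximal ideal $\fq$. An acyclic differential module with a
projective flag is contractible~\cite[Theorem~2.3]{ABI}, so it stays acyclic after base change.
Conversely, suppose $P\otimes_R\kappa(\fq)$ is acyclic, and lift a contracting homotopy to an
endomorphism $\sigma$ of $P$. Then $\partial\sigma+\sigma\partial$ commutes with $\partial$, is
invertible by Nakayama's lemma, and induces zero on $H(P)$. Hence $H(P)=0$.
\end{proof}

For the rest of this section and the next, tensor products of differential modules are taken in
characteristic $p$. If $p$ is odd, the factors are complexes and the Koszul sign rule applies. If
$p=2$, no grading is needed, and every element counts as homogeneous. The dual $P^*$ of an
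admissible $P$ is admissible, since the dual of a triangular basis is triangular in the reverse
order.

We recall normalized length, with proofs of the two standard properties we need. Let $k$ be a
perfect field of characteristic $p$, and put
\[
 A=k[[x_1,\dots,x_d]],\qquad A_e=A^{1/p^e},\qquad A_\infty=\textstyle\bigcup_eA_e.
\]
Call an $A_\infty$-module $M$ \emph{torsion} if each element is killed by a power of
$(x_1,\dots,x_d)$. For a finite subset $S$ of such a module, set
$\lambda_e(S)=p^{-ed}\dim_k(A_eS)$. This is nonincreasing in $e$, because $A_{e+1}$ is free of rank
$p^d$ over $A_e$. Define
\[
 \lambda(M)=\sup_S\ \lim_{e\to\infty}\lambda_e(S)\ \in[0,\infty].
\]

\begin{lemma}\label{lem:length}
The function $\lambda$ is additive on short exact sequences of torsion modules. If
$\varphi\colon M\to N$ is an additive bijection of torsion modules with
$\varphi(az)=a^p\varphi(z)$ for $a\in A_\infty$, then $\lambda(N)=p^d\lambda(M)$.
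\end{lemma}

\begin{proof}
Let $0\to M'\to M\to M''\to0$ be exact, let $S\subseteq M$ be finite, and let $S''$ be its image in
$M''$. For every finite $S'\subseteq M'$ we have
$\lambda_e(S\cup S')\ge\lambda_e(S')+\lambda_e(S'')$. Thus
$\lambda(M)\ge\lambda(M')+\lambda(M'')$.

For the other inequality, fix $e$ and let $S'$ be a finite generating set of $A_eS\cap M'$. For
$f\ge e$, the module $A_fS/A_fS'$ is a quotient of $A_f\otimes_{A_e}A_eS''$. Hence
$\lambda_f(S)\le\lambda_f(S')+\lambda_e(S'')$, and so
$\lim_f\lambda_f(S)\le\lambda(M')+\lambda_e(S'')$. Now let $e\to\infty$.

Finally, $\varphi$ maps $A_{e+1}S$ bijectively onto $A_e\varphi(S)$, and it preserves dimensions
because $k$ is perfect. Therefore $\lambda_e(\varphi(S))=p^d\lambda_{e+1}(S)$.
\end{proof}

Let $B$ be an $A_\infty$-algebra. For a differential $B$-module $X$ with torsion homology, write
$h(X)=\lambda(H(X))$. By the long exact homology sequence, $h$ is subadditive on short exact
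sequences. If $P$ is admissible, a triangular basis filters $X\otimes_BP$ by $\rank_B(P)$ copies of
$X$, up to shift. So $H(X\otimes_BP)$ is torsion and
\begin{equation}\label{eq:flag}
 h(X\otimes_BP)\le\rank_B(P)\,h(X).
\end{equation}
The same argument applies to ordinary length, as in~\cite[Lemma~2.6]{V}.

\begin{proposition}\label{prop:smith}
Let $B$ be a perfect $A_\infty$-algebra, and let $P$ be admissible over $B$ with torsion homology.
Then $p^d\,h(P)\le h(P^{\otimes p})$.
\end{proposition}

\begin{proof}
Put $X=P^{\otimes p}$ and $M=H(T(X))$. Since $u$ is injective on $T(X)$, the module $M/u^nM$ embeds
in $H(T(X)/u^nT(X))$. Filtering first by powers of $u$ and then by the two summands
in~\eqref{eq:T} gives $T(X)/u^nT(X)$ a filtration with $2n$ subquotients $(X,\pm\partial)$. Hence
$M/u^nM$ is torsion and
\[
 \lambda(M/u^nM)\le2n\,h(X).
\]

Let $L\subseteq M$ be the image of the map $\Delta$ of Theorem~\ref{thm:diagonal}. It is a
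$B[u]$-submodule, because every element of $B$ is a $p$th power. Choose $n_0$ with
$u^{n_0}M\subseteq L$. For $n>n_0$ we have $u^nM\subseteq u^{n-n_0}L$, so $L/u^{n-n_0}L$ is a
subquotient of $M/u^nM$. Moreover, $\Delta$ induces a Frobenius-semilinear bijection
$H(P)^{\oplus2(n-n_0)}\to L/u^{n-n_0}L$. Lemma~\ref{lem:length} gives
\[
 2(n-n_0)\,p^d\,h(P)\le2n\,h(X).
\]
Divide by $2n$ and let $n\to\infty$.
\end{proof}

\begin{lemma}\label{lem:finite}
Let $(R,\fm,k)$ be a complete Noetherian local domain of characteristic $p$ and dimension $d$, with
$k$ perfect. Put $R_e=R^{1/p^e}$ and $B=\bigcup_eR_e$. Let $P$ be admissible over $R$ with nonzero
finite-length homology. There is a system of parameters $x=x_1,\dots,x_d$ such that, with respect to
$A=k[[x]]\subseteq R$, the module $H(P_B)$ is torsion and $0<h(P_B)<\infty$.
\end{lemma}

\begin{proof}
Put $r=\rank_R(P)$. The homology of $\End_R(P)\cong P\otimes_RP^*$ has finite length. We may
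therefore choose a system of parameters $x$ that kills the class of $\id_P$. Each $x_i$ then acts
null-homotopically on $P$, so $H(P_B)$ is torsion.

\emph{Finiteness.} The cone of a null-homotopic map splits, so $P$ is a direct summand of
$P\otimes_RK(x;R)$, where $K$ denotes the Koszul complex. By~\eqref{eq:flag} for ordinary length,
\[
 \dim_kH(P\otimes_RR_e)\le r\dim_kH(K(x;R_e)).
\]
Applying the exact triangles $K(a)\to K(ab)\to K(b)$ to each parameter in turn gives
\[
 \dim_kH(K(x;R_e))\le p^{ed}\dim_kH\bigl(K(x^{1/p^e};R_e)\bigr)=p^{ed}\dim_kH(K(x;R)).
\]
The equality comes from the isomorphism $R_e\to R$, $a\mapsto a^{p^e}$. A finite subset $S$ of
$H(P_B)$ lies in the image of $H(P\otimes_RR_e)$ for all large $e$, and then so does $A_eS$. Hence
$h(P_B)\le r\dim_kH(K(x;R))<\infty$.

\emph{Positivity.} Let $I\subseteq B$ be the annihilator of the class of the identity in
$H(\End_B(P_B))$. Elements of $I$ act null-homotopically on $P_B$, so they kill
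\[
 H(P\otimes_RB/\fm B)=H(P\otimes_Rk)\otimes_kB/\fm B.
\]
This is a nonzero free $B/\fm B$-module by Lemma~\ref{lem:support}. Thus $I\subseteq\fm B$,
and~\eqref{eq:flag} gives
\[
 r\,h(P_B)\ \ge\ h(\End_B(P_B))\ \ge\ \lambda(B/I)\ \ge\ \lambda(B/\fm B).
\]
A composition series of $R/(x)$ induces a finite filtration of $B/(x)B$ by quotients of $B/\fm B$.
It therefore suffices to show that $\lambda(B/(x)B)>0$. A regular ring of characteristic $p$ is a
direct summand of each module-finite extension~\cite{Ho}. Applying this to $A_e\subseteq R_f$ for all
$f\ge e$ gives $(x)B\cap A_e=(x)A_e$. So the subset $\{1\}$ of $B/(x)B$ has $\lambda_e(\{1\})=1$ for
all $e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Put $d=\dim R/pR$. Complete $R/pR$, pass to a flat complete local extension of the same dimension
with perfect residue field, and factor out a minimal prime of dimension $d$. In the resulting ring,
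only the maximal ideal lies over the maximal ideal of $R$. By Lemma~\ref{lem:support}, the base
change of $P$ still has nonzero finite-length homology. We may thus assume that $R$ is as in
Lemma~\ref{lem:finite}. Proposition~\ref{prop:smith} and $p-1$ applications of~\eqref{eq:flag} give
\[
 p^d\,h(P_B)\le h(P_B^{\otimes p})\le\rank_R(P)^{p-1}h(P_B),
\]
and Lemma~\ref{lem:finite} allows us to divide by $h(P_B)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Let $\fq$ be any minimal prime of $\Supp H(P)$. Then $P_\fq$ has a finite free flag and nonzero
finite-length homology. The rank of $P$ is constant because the spectrum is connected.
Theorem~\ref{thm:local} gives $\rank_R(P)\ge2^{\height\fq}\ge2^{\codim_RH(P)}$.
\end{proof}

\section{The Tate diagonal over a perfect ring}\label{sec:diagonal}

We now prove Theorem~\ref{thm:diagonal}. The functor $T$ of~\eqref{eq:T} is exact. Call a
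differential $\Ff_p[C_p]$-module $X$ \emph{negligible} if a power of $u$ kills $H(T(X))$. By the long
exact homology sequence, an extension of negligible modules is negligible.

\begin{lemma}\label{lem:negligible}
Let $X$ be a differential $\Ff_p[C_p]$-module.
\begin{enumerate}
\item If $\partial=0$ and $X$ is free over $\Ff_p[C_p]$, then $u$ kills $H(T(X))$.
\item If $X$ is a bounded exact complex of $\Ff_p[C_p]$-modules, then $H(T(X))=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) we have $\ker\nu=\im(\tau-1)$ and $\ker(\tau-1)=\im\nu$, so
$H(T(X))=(\nu X)[u]/u(\nu X)[u]$.

In (2), grade both summands of $T(X)$ by the homological degree in $X$. Then $D$ is the sum of the
exact differential $\partial'=(\partial,-\partial)$, of degree $-1$, and an operator of degree $0$.
Let $z$ be a cycle with lowest component $z_i$. Then $\partial'z_i=0$, so $z_i=\partial'w$ with $w$ of
degree $i+1$. The cycle $z-Dw$ lies in degrees greater than $i$. As $X$ is bounded, repeating this
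shows that $z$ is a boundary.
\end{proof}

If $V$ is an $\Ff_p$-vector space with a homogeneous basis $(v_j)$, its $p$th tensor power
decomposes as a $C_p$-module:
\begin{equation}\label{eq:split}
 V^{\otimes p}=V_{\mathrm{diag}}\oplus V_{\mathrm{free}}.
\end{equation}
Here $V_{\mathrm{diag}}$ has basis $(v_j^{\otimes p})$, and $V_{\mathrm{free}}$ is spanned by the
other basis tensors. The second summand is free over $\Ff_p[C_p]$. The action on the first is
trivial: for odd $p$, cyclically permuting $p$ factors of equal degree introduces no sign.

\begin{lemma}\label{lem:kernel}
Let $B$ be perfect and let $P$ be admissible over $B$. Let $Y$ and $X$ be the $p$th tensor powers of
$P$ over $\Ff_p$ and over $B$, respectively. The kernel $J$ of the surjection $Y\to X$ is negligible.
\end{lemma}

\begin{proof}
First consider the kernel $J_0$ of the multiplication map from the $p$th tensor power of $B$ over
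$\Ff_p$ to $B$. Choose an $\Ff_p$-basis $(a_j)$ of $B$. Since $B$ is perfect, $(a_j^p)$ is also a
basis. So multiplication maps $B_{\mathrm{diag}}$ isomorphically onto $B$. The projection
$J_0\to B_{\mathrm{free}}$ is therefore an equivariant isomorphism, and $J_0$ is free over
$\Ff_p[C_p]$.

Now let $b_1,\dots,b_r$ be a homogeneous triangular basis of $P$. Then
\[
 J=\bigoplus_{(i_1,\dots,i_p)}J_0\cdot b_{i_1}\otimes\dots\otimes b_{i_p}.
\]
Filter $J$ by the weight $i_1+\dots+i_p$. This filtration is finite and $C_p$-stable. The
differential lowers weight, so it is zero on the subquotients. The summands with nonconstant index
are permuted freely, and each summand with constant index is isomorphic to $J_0$. Hence every
subquotient is free over $\Ff_p[C_p]$, and Lemma~\ref{lem:negligible}(1) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diagonal}]
Keep the notation of Lemma~\ref{lem:kernel}. Choose a homogeneous decomposition of $\Ff_p$-vector
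spaces $P=V\oplus\partial U\oplus U$ with $\ker\partial=V\oplus\partial U$, so that $V\cong H(P)$.
Then $Y=V^{\otimes p}\oplus Y'$, where $Y'$ is the sum of the tensor products with at least one factor
$\partial U\oplus U$. Graded by the number of factors in $U$, the summand $Y'$ is a bounded exact
complex of $\Ff_p[C_p]$-modules. By Lemma~\ref{lem:negligible}, $H(T(Y'))=0$ and
\begin{equation}\label{eq:TY}
 H(T(Y))=V_{\mathrm{diag}}[u]^{\oplus2}\oplus H(T(V_{\mathrm{free}})),
\end{equation}
where $u$ kills the last summand.

For a homogeneous cycle $z\in P$, the element $z^{\otimes p}$ is killed by $\partial$, by $\tau-1$,
and by $\nu$. We may therefore define classes in $H(T(X))$ by
\[
 \Delta_0(z)=[(uz^{\otimes p},0)],\qquad \Delta_1(z)=[(0,uz^{\otimes p})].
\]
Clearly $\Delta_i(bz)=b^p\Delta_i(z)$. If $z$ and $z'$ are cycles of the same degree, then
$(z+z')^{\otimes p}-z^{\otimes p}-z'^{\otimes p}=\nu w$ for a cycle $w$. Since $\nu=(\tau-1)^{p-1}$,
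\[
 (u\nu w,0)=D(0,w),\qquad (0,u\nu w)=D\bigl(u(\tau-1)^{p-2}w,0\bigr).
\]
So each $\Delta_i$ is additive in each degree. If $z$ is a boundary, then $z\in\partial U$, and
$\Delta_i(z)$ comes from $H(T(Y'))=0$. Thus $\Delta_0$ and $\Delta_1$ induce Frobenius-semilinear maps
on $H(P)$. Let $\Delta$ be the $\Ff_p[u]$-linear extension of $(\Delta_0,\Delta_1)$.

Evaluating on the chosen basis of $V$ shows that $\Delta$ is the composite
\[
 H(P)[u]^{\oplus2}\cong V_{\mathrm{diag}}[u]^{\oplus2}\xrightarrow{\ u\ }
 V_{\mathrm{diag}}[u]^{\oplus2}\hookrightarrow H(T(Y))\longrightarrow H(T(X)).
\]
By~\eqref{eq:TY} and Lemma~\ref{lem:kernel}, a power of $u$ kills the kernel and cokernel of each
arrow, and hence those of $\Delta$. The source has no $u$-torsion, so $\Delta$ is injective.
\end{proof}

\section{Small ranks in mixed characteristic}\label{sec:examples}

This section proves Theorem~\ref{thm:mixed} and Corollary~\ref{cor:iff}. Here $(R,\fm,k)$ is a
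Noetherian local ring and differentials of complexes have degree $+1$. We first check that Gaussian
elimination preserves the flags we shall use.

\begin{lemma}\label{lem:cancel}
Let $(F,\delta)$ be a bounded complex of finite free $R$-modules. Let $\phi$ be an endomorphism of
degree $3$ such that $D=\delta+\phi$ has square zero. There is a differential module with a finite
free flag whose homology is $H(F,D)$ and whose rank is $\dim_kH(F\otimes_Rk,\delta)$. If $\phi=0$, it
can be taken to be a complex.
\end{lemma}

\begin{proof}
Write $F=G\oplus U\oplus U'$ as a graded module, where $G$ is a minimal subcomplex and $\delta$ maps
$U$ isomorphically onto $U'$. Then $G$ has the stated rank, which settles the case $\phi=0$. In
general, write $\phi_{U'U}$ for the component of $\phi$ from $U$ to $U'$, and similarly for other
components. The map $\alpha=D_{U'U}=\delta+\phi_{U'U}$ is invertible, with inverse the finite sum
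$\sum_j(-\delta^{-1}\phi_{U'U})^j\delta^{-1}$. This inverse lowers degrees by at most one.

It follows that $F=G\oplus U\oplus DU$ and that $U\oplus DU$ is an acyclic differential submodule.
The quotient is $G$, with differential
\[
 \delta|_G+\phi_{GG}-\phi_{GU}\,\alpha^{-1}\phi_{U'G}.
\]
Every term strictly raises degrees, so the submodules $G^{\ge i}$ form a finite free flag.
\end{proof}

Now let $R$ be as in Theorem~\ref{thm:mixed}. Put $n=d-1$, and choose a system of parameters
$2,x_1,\dots,x_n$. Fix $g$ with $0\le2g\le n$. In the exterior algebra $\Lambda_R(e_1,\dots,e_n)$, with
generators of degree $1$, set
\[
 \xi=\sum_{i=1}^nx_ie_i,\qquad y_i=e_{2i-1}e_{2i},\qquad
 \omega=\sum_{i\le g}y_i,\qquad \gamma=\sum_{i<j\le g}y_iy_j.
\]
Multiplication by $\xi$ is the Koszul differential. The $y_i$ are central with square zero, so
\begin{equation}\label{eq:divided}
 \omega^2=2\gamma.
\end{equation}
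We shall adjoin further exterior variables of odd degree. For such a variable $s$, write $s$ also for
left multiplication by it, and $\iota_s$ for the corresponding contraction. Then
$s\iota_s+\iota_ss=1$. Apart from these pairs, the multiplications and contractions anticommute, and
each has square zero.

Both of our rank computations use one module. Let $E=\Lambda_k(e_1,\dots,e_{2g})$ and
\[
 W=H\bigl(E\otimes\Lambda_k(s),\ \omega\iota_s\bigr)=E/\omega E\ \oplus\ (0:_E\omega)s.
\]
Multiplication by the cycles $\eta=\omega s$ and $\gamma$ makes $W$ a module over
$\Omega=k[\eta,\gamma]/(\eta^2,\gamma^2)$.

\begin{lemma}\label{lem:W}
Define $a_g$ and $f_g$ by
\[
 a_g=\sum_{j=1}^g\binom gj2^{\,g-j+\lfloor j/2\rfloor},\qquad 4f_g+2a_g+2^g=4^g.
\]
Then $W\cong\Omega^{\oplus f_g}\oplus(\Omega/\gamma)^{\oplus a_g}\oplus k^{\oplus2^{g+1}}$.
\end{lemma}

\begin{proof}
We decompose $E$ over $\Gamma=k[\omega,\gamma]/(\omega^2,\gamma^2)$. Let
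$N_j=k[y_1,\dots,y_j]/(y_1^2,\dots,y_j^2)$, with $\omega$ and $\gamma$ acting as the first two
elementary symmetric polynomials. Sort the monomials of $E$ according to the variables that occur
without their partner in the pairs $\{e_{2i-1},e_{2i}\}$. This gives
\[
 E\cong\bigoplus_{j=0}^gN_j^{\oplus\binom gj2^{g-j}}.
\]

In $N_3$ the element $1$ generates a free $\Gamma$-module, since $\omega\gamma=y_1y_2y_3$. The
elements $z_1=y_1+y_2$ and $z_2=y_2+y_3$ are killed by $\gamma$. The triples $\omega,z_1,z_2$ and
$\gamma,\omega z_1,\omega z_2$ are bases of the linear and quadratic parts of $N_3$. Hence
$N_3\cong\Gamma\oplus N_1^{\oplus2}$.

The algebra $\Gamma$ is a Hopf subalgebra of the divided power algebra on $\omega$. The element
$\omega$ is primitive, and $\gamma$ has coproduct
$\gamma\otimes1+\omega\otimes\omega+1\otimes\gamma$. For this structure $N_j=N_1^{\otimes j}$. Over a
Hopf algebra, the tensor product of a free module with any module is free. So for $j\ge1$, the module
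$N_{j+2}$ is the sum of $N_j^{\oplus2}$ and a free module. By induction, for $j\ge1$, the module $N_j$
is the sum of a free module and copies of $N_1$ or $N_2$ of total dimension
$2^{\lfloor j/2\rfloor+1}$. Therefore $E$ is the sum of $2^g$ copies of $k$, copies of $N_1$ and $N_2$
of total dimension $2a_g$, and $f_g$ copies of $\Gamma$.

Each summand $k$ of $E$ contributes $k^{\oplus2}$ to $W$. Each other summand $N$ is free over
$k[\omega]/(\omega^2)$, and so contributes $k[\eta]/(\eta^2)\otimes_kN/\omega N$. For $N=\Gamma$ this is
$\Omega$. For $N=N_1$ or $N_2$ we have $\gamma N\subseteq\omega N$, since $\gamma=0$ in $N_1$ and
$\gamma=\omega y_1$ in $N_2$. The contribution is then $\frac12\dim_kN$ copies of $\Omega/\gamma$.
\end{proof}

The binomial theorem and direct evaluation give
\begin{equation}\label{eq:values}
\begin{gathered}
 a_g\le(2+\sqrt2)^g-2^g,\qquad a_4=32+48+16+4=100,\\
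 a_6=192+480+320+240+48+8=1288,\qquad f_6=364.
\end{gathered}
\end{equation}
Put $E'=\Lambda_k(e_{2g+1},\dots,e_n)$ and $m=\dim_kE'=2^{n-2g}$.

\begin{proof}[Proof of Theorem~\ref{thm:mixed}\textup{(1)}]
The lower bound is Theorem~\ref{thm:local}. For the upper bounds, let
$F=\Lambda_R(e_1,\dots,e_n,s,t)$ with $|s|=1$ and $|t|=3$, and set
\[
 \delta=\xi+\omega\iota_s+\gamma\iota_t,\qquad \phi=2(\omega s-2t),\qquad D=\delta+\phi.
\]
The operators $\delta$ and $\phi$ have degrees $1$ and $3$, and $\delta^2=0$. The usual computation
for a Koszul matrix factorization, together with~\eqref{eq:divided}, gives
\[
 D^2=2(\omega^2-2\gamma)=0,\qquad D\iota_t+\iota_tD=-4.
\]
The degree filtration is a finite free flag on $(F,D)$.

Let $\fq\ne\fm$ be a prime. If $2\notin\fq$, the second identity shows that $F\otimes\kappa(\fq)$ is
acyclic. If $2\in\fq$, then $\phi$ vanishes on $F\otimes\kappa(\fq)$ and some $x_i$ is a unit in
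$\kappa(\fq)$. This fiber is then filtered by four exact Koszul complexes, so it is again acyclic. By
Lemma~\ref{lem:support}, $H(F,D)$ has finite length.

On $F\otimes k$, both $D$ and $\delta$ equal $\omega\iota_s+\gamma\iota_t$. This is the cone of $\gamma$
on a complex with homology $W\otimes E'$. By Lemma~\ref{lem:W}, its homology has dimension
\[
 2m\dim_k(0:_W\gamma)=2m\bigl(2f_g+2a_g+2^{g+1}\bigr)
 =2^{d-1}\Bigl(1+\frac{2a_g+3\cdot2^g}{4^g}\Bigr).
\]
In particular $H(F,D)\ne0$, and Lemma~\ref{lem:cancel} shows that $\rho(R)$ is at most this number.
By~\eqref{eq:values} we have $2a_g+3\cdot2^g\le3(2+\sqrt2)^g$, so $g=\lfloor n/2\rfloor$ gives the
first upper bound. If $d\ge9$, then $g=4$ gives $2^{d-1}\cdot504/256=2^d-2^{d-6}$.
\end{proof}

The differential just constructed is not homogeneous. To obtain a complex, we
use~\eqref{eq:divided} to build a chain map instead.

\begin{proof}[Proof of Theorem~\ref{thm:mixed}\textup{(2)}]
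Choose $g,b\ge1$ with $2g+2b\le n$, and put $\beta=y_{g+1}+\dots+y_{g+b}$ and $\epsilon=2^{-b}$. On
$C=\Lambda_R(e_1,\dots,e_n,s,w)$, with $|s|=|w|=1$, set
\[
 \delta=\xi+2w+\omega\iota_s,\qquad \Theta=\beta w+\gamma\iota_w-\omega s.
\]
These operators have degrees $1$ and $3$, and
\[
 \delta^2=0,\qquad \delta\Theta+\Theta\delta=2\gamma-\omega^2=0.
\]
So $\Theta$ is a chain map $C\to C[3]$. Let $F$ be its cone. The complex $C$ is an extension of two
shifted Koszul complexes on $x_1,\dots,x_n,2$. Hence $H(C)$ and $H(F)$ have finite length.

In the basis $1,w$ we have $H(C\otimes k)=(W\otimes E')^{\oplus2}$, and $\Theta$ induces
\[
 \bar\Theta=\eta+\Theta',\qquad
 \Theta'=\begin{pmatrix}0&\gamma\\ \beta&0\end{pmatrix},\qquad \Theta'^2=\beta\gamma.
\]
Thus $\dim_kH(F\otimes k)=2\dim_k\ker\bar\Theta$. On $E'$ we have $\beta^2=0$, and the K\"unneth
formula gives $\dim_kH(E',\beta)=\epsilon m$. So $\beta$ has rank $(1-\epsilon)m/2$ on $E'$.

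We compute $\ker\bar\Theta$ on the summands from Lemma~\ref{lem:W}. On a summand $k$, both $\eta$ and
$\gamma$ vanish, so the kernel has dimension $2m-(1-\epsilon)m/2=(3+\epsilon)m/2$. Each other summand,
tensored with $E'$, has the form $k[\eta]/(\eta^2)\otimes U$, with $\beta$ and $\gamma$ acting on $U$.
For $v,v'\in U^{\oplus2}$,
\[
 \bar\Theta(v+\eta v')=\Theta'v+\eta(v+\Theta'v').
\]
The kernel is therefore isomorphic to that of $\beta\gamma$ on $U^{\oplus2}$. For $\Omega/\gamma$ we
have $U=E'$, and the kernel has dimension $2m$. For $\Omega$ we have
$U=k[\gamma]/(\gamma^2)\otimes E'$, and it has dimension $4m-(1-\epsilon)m=(3+\epsilon)m$. Adding
these,
\[
 \dim_kH(F\otimes k)=2^d\cdot\frac{(3+\epsilon)(f_g+2^g)+2a_g}{4^g}.
\]
This is positive, so $H(F)\ne0$, and it bounds $\rho_c(R)$ by Lemma~\ref{lem:cancel}.

If $d\ge15$, take $g=6$ and $b=1$. By~\eqref{eq:values} the numerator is
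$\frac72\cdot428+2576=4074$, which is less than $4^6=4096$. For the asymptotic bound, take
$g=b=\lfloor n/4\rfloor$. Then $\epsilon\to0$, $a_g/4^g\to0$, and $f_g/4^g\to\frac14$, so the fraction
tends to $\frac34$.
\end{proof}

\begin{example}
Over the regular ring $\Z_2[[x_1,\dots,x_8]]$, the first construction gives a flagged differential
module of rank $504<2^9$. Over $\Z_2[[x_1,\dots,x_{14}]]$, the second gives a minimal complex of rank
$32592<2^{15}$. Its homology is $\Ff_2$ in four consecutive degrees, since $\omega$ and $\Theta$ induce
zero on homology for degree reasons.
\end{example}

\begin{proof}[Proof of Corollary~\ref{cor:iff}]
Theorem~\ref{thm:local} shows that (iii) implies (ii), and (ii) clearly implies (i). Suppose that
(iii) fails. If $2\in\fm$, then $\dim R/2R=d-1$. By Theorem~\ref{thm:mixed}, (ii) fails for $d\ge9$ and
(i) fails for $d\ge15$.

If $2$ is a unit, we use the construction of Iyengar and Walker. For $d\ge8$ and
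$\operatorname{char}k\ne2$, there is an element of degree $2$ in $\Lambda_k(e_1,\dots,e_d)$ such that
the kernel and cokernel of multiplication by it have total dimension
$2^d-2^{d-6}$~\cite[Corollary~2.3]{IW}. Lift it to $\Lambda_R(e_1,\dots,e_d)$, where it acts on the
Koszul complex of a system of parameters. Lemmas~\ref{lem:support} and~\ref{lem:cancel}, applied to
the cone, give $\rho(R)\le\rho_c(R)\le2^d-2^{d-6}$.
\end{proof}

\section{Resolutions over complete intersections}\label{sec:modules}

This section proves Theorem~\ref{thm:modules}. We return to homological indexing, and write $\ell$
for length and $\chi$ for the Euler characteristic.

Let $F$ be a complex of finite free modules in degrees $0,\dots,d$ with finite-length homology over a
local ring $R$. Let $X$, $S$, and $L$ be its tensor, symmetric, and exterior squares, formed through
the Dold--Kan correspondence as in~\cite{GS} and~\cite[\S2]{VW}. These are complexes of finite free
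modules in degrees $0,\dots,2d$ with finite-length homology. The complex $X$ is homotopy equivalent
to $F\otimes_RF$, and there is an exact sequence $0\to L\to X\to S\to0$. The second Adams operation
sends $[F]$ to $[S]-[L]$. We use the following theorem of Gillet and Soul\'e~\cite[\S7]{GS}, which is
also the input to~\cite{W}: if $R$ is a complete intersection of dimension $d$, then
\begin{equation}\label{eq:GS}
 \chi(S)-\chi(L)=2^d\chi(F).
\end{equation}
When $2$ is a unit, $S$ is a direct summand of $X$, and the next inequality is immediate. We show
that it holds without this splitting.

\begin{proposition}\label{prop:sym}
If $R$ is Cohen--Macaulay of dimension $d$ and $2$ is a nonzerodivisor on $R$, then
\[
 \chi(S)\le\sum_{b\text{ even}}\ell\bigl(H_b(F\otimes_RF)\bigr).
\]
\end{proposition}

\begin{proof}
Let $\tau$ be the transposition on $X$, and let $Y$ be the total complex of the first-quadrant double
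complex
\[
 X\xleftarrow{\ 1-\tau\ }X\xleftarrow{\ 1+\tau\ }X\xleftarrow{\ 1-\tau\ }\cdots.
\]
Let $a\ge0$ index the columns and let $b$ be the degree in $X$. Fix an even integer $n\ge2d$. For a
graded module with finite-length components, let $\chi_n$ be the alternating sum of the lengths in
degrees at most $n$. For $r\ge2$, the pages of either spectral sequence, graded by total degree,
satisfy
\begin{equation}\label{eq:morse}
 \chi_n(E^{r+1})=\chi_n(E^r)-\ell\bigl(\im(d^r\colon E^r_{n+1}\to E^r_n)\bigr).
\end{equation}

The first spectral sequence has $E^2_{a,b}=H_a(C_2,H_b(X))$. For a finite-length $R[C_2]$-module $N$,
all the modules $H_a(C_2,N)$ with $a\ge1$ have the same length, namely
\[
 \ell(N)-\ell((1-\tau)N)-\ell((1+\tau)N),
\]
and this is at most $\ell(H_0(C_2,N))$. So a row with $b$ even contributes
$\ell(H_0(C_2,H_b(X)))\le\ell(H_b(X))$ to $\chi_n(E^2)$, and a row with $b$ odd contributes at most
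$0$. By~\eqref{eq:morse},
\[
 \chi_n(H(Y))\le\sum_{b\text{ even}}\ell(H_b(X)).
\]

It remains to show that $\chi_n(H(Y))=\chi(S)$, for which we use the other spectral sequence. Let
$\Phi^*$ denote Frobenius pullback over $R/2R$. For a finite free module $V$ there are natural
isomorphisms
\[
 H_a(C_2,V\otimes_RV)\cong
 \begin{cases}
  S^2V&\text{if }a=0,\\
  \Phi^*(V/2V)&\text{if $a$ is odd},\\
  0&\text{if $a>0$ is even}.
 \end{cases}
\]
Indeed, a basis splits $V\otimes_RV$ into a free $R[C_2]$-module and one trivial module $R$ for each
diagonal tensor. The vanishing holds because $2$ is a nonzerodivisor, and the isomorphism for odd $a$
is induced by $v\mapsto v\otimes v$. Put $G=\Phi^*(F/2F)$. The second page then has $H_b(S)$ in column
$0$, has $H_b(G)$ in each odd column, and is zero elsewhere.

If $2$ is a unit, then $G=0$. Otherwise $G$ is a free complex in degrees $0,\dots,d$ with
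finite-length homology over the ring $R/2R$, which has depth $d-1$. The acyclicity
lemma~\cite[Lemme~1.8]{PS}, applied to $0\to G_d\to\dots\to G_1$, gives $H_b(G)=0$ for $b\ge2$. In
characteristic $2$ the natural sequence $0\to\Phi^*V\to S^2V\to\Lambda^2V\to0$ is exact. As
in~\cite[\S2]{VW}, it yields an exact sequence $0\to G\to S/2S\to L/2L\to0$. Since $S/2S$ and $L/2L$
are quasi-isomorphic to the cones of $2$ on $S$ and $L$, they have Euler characteristic zero. Thus
$\chi(G)=0$.

Each odd column $a<n$ therefore contributes $-\chi(G)=0$ to $\chi_n(E^2)$, so $\chi_n(E^2)=\chi(S)$.
The only possibly nonzero term of total degree $n+1$ lies in the row $b=0$. In this spectral sequence
$d^r$ lowers $b$ by $r$, so that term supports no differential. By~\eqref{eq:morse},
$\chi_n(H(Y))=\chi(S)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:modules}]
After localizing at a minimal prime of $M$ and completing, we may assume that $R$ is a complete local
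complete intersection of dimension $d$ and that $M$ has finite length. We must show that the minimal
free resolution $F$ of $M$ has rank at least $2^d$. This is clear if $d=0$, and it follows from
Theorem~\ref{thm:local} if $\dim R/2R=d$. In the remaining case $d\ge1$, and $2$ is a nonzerodivisor
because $R$ is Cohen--Macaulay.

The resolution $F$ has length $d$. Since $d\ge1$, its even and odd parts have the same rank. Hence
$\chi(S)+\chi(L)=\chi(F\otimes_RM)=0$, and~\eqref{eq:GS} becomes $\chi(S)=2^{d-1}\ell(M)$.
Proposition~\ref{prop:sym} now gives
\[
 2^{d-1}\ell(M)\ \le\ \sum_{b\text{ even}}\ell\bigl(\Tor^R_b(M,M)\bigr)
 \ \le\ \tfrac12\rank_R(F)\,\ell(M),
\]
so $\rank_R(F)\ge2^d$.
\end{proof}

\end{document}
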